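# The optimal barrier parameter of ℓ_p cones and of separable convex constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let δ = |1 − 2/p|. We prove that the optimal parameter of a logarithmically homogeneous self-concordant barrier on the cone {(x₀, x) ∈ ℝ×ℝⁿ : ‖x‖_p ≤ x₀} is 2 + Θ(δn^{1/3} + δ³n). The optimal parameter of the ℓ_p ball is Θ(1 + δ³n). The constants are independent of n and p. This proves a conjecture of Bubeck, Cohen, Lee and Li in a sharp form. The same laws hold for the epigraph of ψ(z₁) + … + ψ(zₙ), for every nondegenerate convex ψ, with δ replaced by an explicit invariant of ψ. We also determine how well the ℓ_p ball can be approximated by bodies with a given barrier parameter.

## 1. Introduction

A *domain* is a closed convex set with nonempty interior that contains no line. A *ϑ-barrier* on a domain $Q$ is a convex $C^3$ function $F$ on $\operatorname{int}Q$ that tends to $+\infty$ at the boundary and satisfies

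$$|D^3F(y)[h,h,h]|\le 2\|h\|_y^3,\qquad DF(y)[h]^2\le\vartheta\|h\|_y^2,\qquad\text{where }\|h\|_y^2=D^2F(y)[h,h].$$

A *ν-LHSCB* on a cone is a ν-barrier with $F(sy)=F(y)-\nu\log s$. Write $\vartheta(Q)$ and $\nu(K)$ for the infima of the attainable parameters. They govern the $O(\sqrt\vartheta\log(1/\varepsilon))$ iteration bound of interior-point methods [NN].

Throughout, $O(\cdot)$, $\gtrsim$ and $\asymp$ hide absolute constants only. Put

$$B_p^n=\{x\in\mathbb R^n:\|x\|_p\le1\},\qquad L_p^n=\{(x_0,x):\|x\|_p\le x_0\},\qquad \delta=|1-2/p|,$$

and let $p_*=\max\{p,\,p/(p-1)\}$.

### Previous results

The optimal parameters never exceed the dimension [LY, H2]. It is known that $\nu(L_2^n)=2$ and $\nu(L_1^n)=\nu(L_\infty^n)=n+1$ [H1]. For other $p$, the best results were the following.

- Zhang, Fu and Dai [ZFD] proved that the three-dimensional power cone with exponent $1/p$ has optimal parameter $3p_*/(p_*+1)$. They raised the question of higher-dimensional power cones.
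- Pirau and Hildebrand [PH] proved $\nu(L_p^n)\ge\max\{3p_*/(p_*+1),\,1+n^{\delta/2}\}$.
- Bubeck, Cohen, Lee and Li [BCLL] proved the lower bounds $\Omega(n^\delta)$ and $\tilde\Omega(n^{1/p_*})$ for $\vartheta(B_p^n)$. For barriers invariant under coordinate sign changes, they proved the bound $n/(O(p_*)\log n)^{1/\delta}$. They conjectured that this holds without the symmetry assumption.

For $p=3$, for example, the order of growth was known only to lie between $n^{1/3}$ and $n$. See [PH, §4.3] for a recent summary.

### New results

**Theorem 1.** For all $n\ge2$ and $1\le p\le\infty$,

$$\vartheta(B_p^n)\asymp1+\delta^3n,\qquad \nu(L_p^n)-2\asymp\delta n^{1/3}+\delta^3n .$$

This proves the conjecture of [BCLL] and removes its logarithmic factor. The upper bounds are also new. For instance, the parameter stays bounded exactly when $|p-2|=O(n^{-1/3})$.

Theorem 1 comes from a general law. Let $\psi:\mathbb R\to\mathbb R\cup\{+\infty\}$ be a convex function whose epigraph is a domain. Set

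$$E_n(\psi)=\Big\{(t,z):t\ge\sum_{i=1}^n\psi(z_i)\Big\},\qquad K_n(\psi)=\operatorname{cl}\{(y_0,y):y_0>0,\ y/y_0\in E_n(\psi)\}.$$

Let $\Gamma=\{(u,v):v\in\partial\psi(u)\}$, and define

$$\beta(\psi)=\sup\left|\frac{u_1-u_0}{u_2-u_0}-\frac{v_1-v_0}{v_2-v_0}\right|\in[0,1].$$

The supremum is over coordinatewise ordered triples $(u_0,v_0)\le(u_1,v_1)\le(u_2,v_2)$ in $\Gamma$ with $u_0<u_2$ and $v_0<v_2$. This is a version of the Beurling–Ahlfors quasisymmetry constant of $\psi'$. It vanishes only for quadratics.

**Theorem 2.** For every such $\psi$ and every $n\ge1$, with $\beta=\beta(\psi)$,

$$\vartheta(E_n(\psi))\asymp1+\beta^3n,\qquad \nu(K_n(\psi))-2\asymp\beta n^{1/3}+\beta^3n .$$

So the parameter grows linearly in $n$ unless $\psi$ is quadratic, however smooth $\psi$ is. The cone $K_1(|u|^p)$ is the power cone of [ZFD].

For fixed $p\ne2$, even approximation within a constant factor does not avoid linear growth.

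**Theorem 3.** For $1\le k\le n$, let $D_p(n,k)$ be the infimum of those $D$ for which some convex body $Q$ with $B_p^n\subseteq Q\subseteq DB_p^n$ has a $k$-barrier. Then

$$D_p(n,k)\asymp(n/k)^{|1/2-1/p|}.$$

These theorems are sharp up to absolute constants. We do not determine the constants.

### Method

We show that a barrier with small parameter makes the squared distance to $Q$ uniformly close to a function with small third derivative. By Lindeberg's replacement argument, its expectation under a product measure then depends essentially on two moments only. A set for which this fails must have a large parameter.

Koehler and Sohn [KS] recently combined a given barrier with Lindeberg's method to prove universality in ellipsoid fitting. We use this connection in the opposite direction, as an obstruction to all barriers. For the upper bounds we modify the entropic barrier of Bubeck and Eldan [BE] by subtracting its Gaussian part and rescaling.

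## 2. Standard facts

Facts (S1)–(S5) are in [NN, Chapters 2 and 5]. Let $F$ be a ϑ-barrier on $Q$, and let $y\in\operatorname{int}Q$.

**(S1)** $D^2F(y)$ is positive definite, and $y+h\in\operatorname{int}Q$ whenever $\|h\|_y<1$. Also $\vartheta\ge1$.

**(S2)** $DF(y)[y'-y]\le\vartheta$ for $y'\in Q$. If $h$ is a recession direction of $Q$, then $\|h\|_y\le-DF(y)[h]$.

**(S3)** Restriction to an affine subspace meeting $\operatorname{int}Q$ does not increase the parameter. Parameters add when barriers are added. If $Q$ is bounded, its image under a surjective linear map has a ϑ-barrier.

**(S4)** A ν-LHSCB satisfies $D^2F(y)[y,h]=-DF(y)[h]$ and $\|y\|_y^2=\nu$. In dimension at least two, $\nu\ge2$.

**(S5)** Let $G$ be a closed convex function with open effective domain $\Omega$. Suppose $G$ is $C^3$ on $\Omega$, $D^2G\succ0$, and $|D^3G[h,h,h]|\le\text{const}\cdot D^2G[h,h]^{3/2}$. Then the conjugate $G^*$ has open effective domain $\nabla G(\Omega)$, is $C^3$ there, and tends to $+\infty$ at its boundary.

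The inequality $DF[h]^2\le\vartheta D^2F[h,h]$ says that $e^{-F/\vartheta}$ is concave. This function therefore has an affine majorant, so

$$F(y)\ge-\vartheta\log(1+|y|)-\text{const}.\tag{1}$$

We also use Hildebrand's criterion [H3, Theorem 2].

**(H)** Let $f$ be $C^3$ on an open convex set and let $\nu\ge2$. Put

$$\mathcal S_f(h)=D^2f[h,h]-Df[h]^2,\qquad \mathcal T_f(h)=D^3f[h,h,h]-6D^2f[h,h]Df[h]+4Df[h]^3 .$$

The function $\nu\,(f(y/y_0)-\log y_0)$ has positive definite Hessian and satisfies the self-concordance inequality if and only if $\mathcal S_f\succ0$ and

$$|\mathcal T_f|\le2\,\frac{\nu-2}{\sqrt{\nu-1}}\,\mathcal S_f^{3/2}.$$

## 3. A general lower bound

Let $Q\subset\mathbb R^d$ be a domain, $A:\mathbb R^d\to\mathbb R^n$ a linear map, and $b\in\mathbb R^d$. With $|\cdot|$ the Euclidean norm, put

$$q_x(y)=\langle b,y\rangle+\tfrac12|x-Ay|^2,\qquad W(x)=\min_{y\in Q}q_x(y).$$

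Assume that each $q_x$ has bounded sublevel sets on $Q$. The two main examples are:

- $b=0$ and $A=I$, which gives $W=\frac12\operatorname{dist}(\cdot,Q)^2$.
- $Q=\operatorname{epi}\Psi$ and $q_x(t,z)=t+\frac12|x-z|^2$, which gives the Moreau envelope of $\Psi$.

Call bounded random vectors $X,Y\in\mathbb R^n$ a *matched pair* if each has independent coordinates and $\mathbb EX_i=\mathbb EY_i$, $\mathbb EX_i^2=\mathbb EY_i^2$ for all $i$. Put

$$\Delta=|\mathbb EW(X)-\mathbb EW(Y)|,\qquad \rho=\sum_i\big(\mathbb E|X_i-\mathbb EX_i|^3+\mathbb E|Y_i-\mathbb EY_i|^3\big).$$

**Theorem 4.** If $Q$ has a ϑ-barrier, then every matched pair satisfies

$$\Delta\le0.51\,\vartheta^{1/3}\rho^{2/3}.$$

*Proof.* Let $F$ be the barrier. For $\lambda>0$ define

$$g_\lambda(x)=\min_y\{\lambda q_x(y)+F(y)\}.$$

On $Q$ the function $q_x$ grows at least linearly. By (1) and (S1), there is a unique minimizer $y=y(\lambda,x)$, and it is interior. It is a $C^2$ function of $(\lambda,x)$ by the implicit function theorem. Since $\nabla g_\lambda(x)=\lambda(x-Ay)$, the function $g_\lambda$ is $C^3$.

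*Third derivatives.* Put $H=\nabla^2F(y)$ and $k=D_xy[h]$. Differentiating the optimality condition gives

$$Hk=\lambda A^{\mathsf T}(h-Ak),\qquad\text{hence}\qquad \|k\|_y^2=\lambda\langle Ak,h-Ak\rangle\le\tfrac\lambda4|h|^2.\tag{2}$$

It also gives

$$D^2g_\lambda[h,h]=\lambda|h|^2-\lambda^2\big\langle A^{\mathsf T}h,(H+\lambda A^{\mathsf T}A)^{-1}A^{\mathsf T}h\big\rangle .$$

Differentiating once more yields $D^3g_\lambda[h,h,h]=D^3F(y)[k,k,k]$.

Let $M$ be a constant such that $|D^3F(y)[k,k,k]|\le2M\|k\|_y^3$ for all $y,k$ arising in this way. We may always take $M=1$. By (2),

$$|D^3g_\lambda[h,h,h]|\le\tfrac14M\lambda^{3/2}|h|^3.\tag{3}$$

*Approximation.* We have $\partial_\lambda g_\lambda(x)=q_x(y)$. Let $a_\pm$ be constants such that, for all $\lambda$ and $x$,

$$a_-\le\lambda\,(q_x(y)-W(x))\le a_+.\tag{4}$$

We may always take $a_-=0$ and $a_+=\vartheta$. Indeed, for $y'\in Q$, convexity and (S2) give

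$$\lambda(q_x(y)-q_x(y'))\le\lambda Dq_x(y)[y-y']=DF(y)[y'-y]\le\vartheta .$$

Now set $U=(g_{2\lambda}-g_\lambda)/\lambda$. Integrating (4) over $[\lambda,2\lambda]$, and using (3) with $(2^{3/2}+1)/4<1$, we obtain

$$\frac{a_-\log2}{\lambda}\le U-W\le\frac{a_+\log 2}{\lambda},\qquad |D^3U[h,h,h]|\le M\sqrt\lambda\,|h|^3 .$$

*Replacement.* Take $X$ and $Y$ independent, and replace $X_i$ by $Y_i$ one coordinate at a time. At each step, expand $U$ to second order in that coordinate about the common mean. The terms of order at most two have equal expectations. Hence $|\mathbb EU(X)-\mathbb EU(Y)|\le M\sqrt\lambda\,\rho/6$, and

$$\Delta\le\frac{(a_+-a_-)\log2}{\lambda}+\frac{M\sqrt\lambda\,\rho}{6}\qquad\text{for all }\lambda>0.\tag{5}$$

We may assume $\rho>0$. Take $M=1$, $a_+-a_-=\vartheta$ and $\lambda=4(\vartheta/\rho)^{2/3}$. The result follows because $\frac14\log2+\frac13<0.51$. ∎

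## 4. Proof of Theorem 3

**Lower bound.** Suppose $B_p^n\subseteq Q\subseteq DB_p^n$ and $Q$ has a $k$-barrier. Put $N=\lceil1000k\rceil$. If $N>n$, the claim follows from $D\ge1$, so assume $N\le n$.

Let $X$ be uniform on $\{\pm1\}^n$. Let the $Y_i$ be independent, equal to each of $\pm\sqrt{n/N}$ with probability $N/(2n)$, and zero otherwise. This is a matched pair with $\rho\le2n^{3/2}N^{-1/2}$. For every $r>0$, Theorem 4 gives

$$\big|\mathbb E\operatorname{dist}(X,rQ)^2-\mathbb E\operatorname{dist}(Y,rQ)^2\big|\le2n(k/N)^{1/3}\le n/5.\tag{6}$$

Let $p'$ be the conjugate exponent of $p$.

*Case $p\ge2$.* Take $r=n^{1/p}$, so that $X\in rQ$. Let $P$ be the point of $rQ$ nearest to $Y$. By (6), $\mathbb E|Y-P|^2\le n/5$. Since $\mathbb E|Y|^2=n$, the Cauchy–Schwarz and Hölder inequalities give

$$n/2\le\mathbb E\langle Y,P\rangle\le rD\,\mathbb E\|Y\|_{p'}\le Dn^{1/p}\sqrt{n/N}\,N^{1/p'}.$$

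Thus $D\ge\frac12(n/N)^{1/2-1/p}$.

*Case $p<2$.* Take $r=\sqrt{n/N}\,(2N)^{1/p}$. Let $S$ be the size of the support of $Y$. Deleting $(S-2N)_+$ nonzero entries puts $Y$ in $rQ$. Hence

$$\mathbb E\operatorname{dist}(Y,rQ)^2\le(n/N)\,\mathbb E|S-N|\le n/\sqrt N\le n/31 .$$

Let $P$ be the point of $rQ$ nearest to $X$. By (6), $\mathbb E|X-P|^2\le n/4$. Therefore $n/2\le\mathbb E\langle X,P\rangle\le rDn^{1/p'}$, which gives $D\ge\frac14(n/N)^{1/p-1/2}$.

**Upper bound.** For $k<3$ use a Euclidean ball, which has a 1-barrier. Otherwise split $x$ into $j=\lfloor k/3\rfloor$ blocks $x^{(i)}$ of size at most $\lceil n/j\rceil$. The norm $\|(|x^{(i)}|)_{i\le j}\|_p$ is equivalent to $\|x\|_p$ with distortion at most $\lceil n/j\rceil^{\delta/2}$. Its unit ball is a projection of the bounded set

$$\{(x,s):|x^{(i)}|\le s_i\text{ for all }i,\ s\in B_p^j\}.$$

This set has a $(2j+j)$-barrier, formed from $j$ Lorentz-cone barriers and the universal barrier of $B_p^j$ [LY]. Apply (S3). ∎

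**A consequence for lifts.** Suppose $Q$ as above is a linear image of a strictly feasible affine slice of a cone with a $k$-barrier. Intersecting the slice with a large ball adds 1 to the parameter and at most doubles $D$. So the lower bound applies to lifts, by (S3). For semidefinite and second-order lifts, strict feasibility can be arranged by passing to a face. Hence, for fixed $p\ne2$ and $D$, a semidefinite lift of $Q$ needs matrices of order $\Omega_{p,D}(n)$. A second-order lift needs $\Omega_{p,D}(n)$ cones, whatever their dimensions.

## 5. Barriers with parameter close to 2

The term $\beta n^{1/3}$ requires a refinement of Theorem 4.

**Proposition 5.** There is an absolute constant $\eta_0>0$ with the following property. Let $Q=\operatorname{epi}\Psi$ be a domain, and let $W$ be the Moreau envelope of $\Psi$. Suppose the closed cone over $\{1\}\times Q$ has a $(2+\eta)$-LHSCB $\Phi$ with $\eta\le\eta_0$. Then every matched pair satisfies $\Delta=O(\eta\rho^{2/3})$.

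*Proof.* Put $F=\Phi(1,\cdot)$ and $\ell=DF$. Write $\langle\cdot,\cdot\rangle_y$ for $D^2F(y)$. Let $\mathbf e=(1,0)$ be the $t$-direction and $\hat{\mathbf e}=\mathbf e/\|\mathbf e\|_y$. We show that (5) holds with $a_+-a_-=\eta$ and $M=O(\eta)$. Taking $\lambda=\rho^{-2/3}$ then proves the proposition.

*Step 1: the gap.* Use the local norm of $\Phi$ at $(1,y)$. By (S4), this point has squared norm $2+\eta$. By (S1), its distance to the hyperplane $\{y_0=0\}$ is at least 1. Its projection onto that hyperplane therefore has squared norm at most $1+\eta$. By (S4), $F$ is a $(1+\eta)$-barrier, so we may take $a_+=1+\eta$.

At $y=(t,z)$, facts (S1) and (S2) give

$$-\ell(\mathbf e)\ge\|\mathbf e\|_y\ge\frac1{t-\Psi(z)}.\tag{7}$$

At $y(\lambda,x)$ we have $-\ell(\mathbf e)=\lambda$. Hence $q_x(y)-W(x)\ge t-\Psi(z)\ge1/\lambda$, and we may take $a_-=1$.

*Step 2: the third derivative.* Apply (H) to $f=F/(2+\eta)$. It gives

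$$D^3F[h,h,h]=3\ell(h)\|h\|_y^2-\ell(h)^3+O(\eta)\|h\|_y^3 .$$

By polarization,

$$\begin{aligned}D^3F[h_1,h_2,h_3]={}&\ell(h_1)\langle h_2,h_3\rangle_y+\ell(h_2)\langle h_1,h_3\rangle_y+\ell(h_3)\langle h_1,h_2\rangle_y\\&-\ell(h_1)\ell(h_2)\ell(h_3)+O(\eta)\|h_1\|_y\|h_2\|_y\|h_3\|_y .\end{aligned}\tag{8}$$

Since $A\mathbf e=0$, the vectors $k$ in (2) satisfy $\langle k,\mathbf e\rangle_y=0$. By (8), to obtain $M=O(\eta)$ it suffices to prove

$$\langle k,\mathbf e\rangle_y=0\quad\Longrightarrow\quad\ell(k)=O(\eta)\|k\|_y.\tag{9}$$

*Step 3: proof of (9).* The dual norm of $\ell$ is at most $\sqrt{1+\eta}$, and $\ell(\hat{\mathbf e})\le-1$ by (7). So at every point, and for every $k$ orthogonal to $\mathbf e$,

$$\ell(\hat{\mathbf e})=-1+O(\eta),\qquad \ell(k)^2\le\eta\|k\|_y^2.\tag{10}$$

Move up the vertical ray from $y$ at unit speed, so that $y'(\sigma)=\hat{\mathbf e}$. By (7) the ray has infinite length. Let $k(\sigma)\in k+\mathbb R\mathbf e$ be the vector orthogonal to $\mathbf e$ at $y(\sigma)$. Differentiating the orthogonality relation gives

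$$k'=-D^3F[\hat{\mathbf e},\hat{\mathbf e},k]\,\hat{\mathbf e}.$$

By (8) and (10),

$$D^3F[\hat{\mathbf e},\hat{\mathbf e},k]=\ell(k)\big(1-\ell(\hat{\mathbf e})^2\big)+O(\eta)\|k\|_y=O(\eta)\|k\|_y .$$

Consequently,

$$\frac d{d\sigma}\ell(k)=\langle\hat{\mathbf e},k\rangle_y+\ell(k')=O(\eta)\|k\|_y .$$

Also $\langle k,k'\rangle_y=0$, so for small $\eta_0$,

$$\frac d{d\sigma}\|k\|_y^2=D^3F[\hat{\mathbf e},k,k]=\ell(\hat{\mathbf e})\big(\|k\|_y^2-\ell(k)^2\big)+O(\eta)\|k\|_y^2\le-\tfrac12\|k\|_y^2 .$$

Thus the local norm of $k(\sigma)$ is at most $e^{-\sigma/4}$ times its initial value, and $\ell(k(\sigma))\to0$. Integrating $\frac d{d\sigma}\ell(k)$ over $[0,\infty)$ gives (9). ∎

## 6. The lower bounds in Theorem 2

Call $a\psi(u_0+a'u)+(\text{affine function})$, with $a,a'>0$, a *rescaling* of $\psi$. Rescaling preserves $\beta$. It changes $E_n$ by an affine isomorphism and $K_n$ by a linear one.

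**Lemma 6.** Suppose $\beta=\beta(\psi)>0$. After rescaling $\psi$, there is a finitely valued matched pair with $\rho>0$ for which the Moreau envelope of $\sum_i\psi(z_i)$ satisfies

$$\Delta\ge\tfrac1{800}\,\beta n^{1/3}\rho^{2/3}.$$

*Proof.* Choose a triple with value at least $\beta/2$ in the definition of $\beta$. Rescale so that its outer points are $(0,0)$ and $(1,1)$.

The Moreau envelope $w$ of $\psi$ is $C^1$, and $w'(u+v)=v$ for $(u,v)\in\Gamma$. So $w'(x)-x/2$ vanishes at $0$ and $2$, and has absolute value at least $\beta/4$ at $x=u_1+v_1$.

Suppose that on every compact interval $I$ some polynomial $P_I$ of degree at most two satisfies $|w-P_I|\le Z|I|^2$. We bound $Z$ from below by the classical dyadic argument.

Fix $x\in I_0=[0,2]$, and let $I_0\supset I_1\supset\cdots$ be successive halves containing $x$. Markov's inequality for quadratics states that $\max_I|P'|\le8|I|^{-1}\max_I|P|$. It gives

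$$|P_{I_j}'(x)-P'_{I_{j+1}}(x)|\le40Z|I_{j+1}|.$$

Applied to $P_{I_j}$ minus the tangent line of $w$ at $x$, it also gives $P'_{I_j}(x)\to w'(x)$. Summing, we get $|w'-P_{I_0}'|\le80Z$ on $[0,2]$.

So $w'(x)-x/2$ is within $80Z$ of an affine function and vanishes at both endpoints. It is therefore bounded by $160Z$, which forces $Z\ge\beta/640$.

It follows that on some interval, of length $L$, the best uniform approximation of $w$ by quadratics has error at least $\beta L^2/1000$. By Chebyshev's alternation theorem, this error is attained with alternating signs at four points. The third divided difference at these points has alternating coefficients and annihilates quadratics. Normalize its positive and negative parts to probability measures. This gives random variables $\xi,\xi'$ with equal first two moments and

$$|\mathbb Ew(\xi)-\mathbb Ew(\xi')|\ge\beta L^2/500 .$$

Let $X$ and $Y$ consist of independent copies of $\xi$ and $\xi'$. Since $W(x)=\sum_iw(x_i)$, we have $\Delta\ge n\beta L^2/500$. Also $0<\rho\le2nL^3$. ∎

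The lower bounds in Theorem 2 are trivial if $\beta=0$. Otherwise put $\kappa=\beta n^{1/3}$. Theorem 4 and Lemma 6 give $\vartheta(E_n)\gtrsim\kappa^3$, and always $\vartheta(E_n)\ge1$.

Now let $K_n$ have a $(2+\eta)$-LHSCB.

- If $\eta\le\eta_0$, Proposition 5 and Lemma 6 give $\kappa=O(\eta)$. Hence $\kappa+\kappa^3=O(\eta)$.
- If $\eta>\eta_0$, restriction to $E_n$ gives $\kappa^3=O(2+\eta)$. Hence $\kappa+\kappa^3\le1+2\kappa^3=O(\eta)$.

This proves both lower bounds.

## 7. The upper bounds in Theorem 2

Since $\vartheta(E_n)\le\nu(K_n)$, it suffices to bound $\nu(K_n)$. Let $\beta_0\le1/4$ be a small absolute constant, fixed below. If $\beta>\beta_0$, the bound $\nu(K_n)\le n+2$ of [H2] suffices. Assume from now on that $\beta\le\beta_0$.

### 7.1 Almost Gaussian measures

The set $\Gamma$ is a continuous monotone curve, parametrized by $u+v\in\mathbb R$. It is not a horizontal or vertical line, since $\operatorname{epi}\psi$ is a domain. Each of the following would force $\beta=1$.

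- $\Gamma$ contains a horizontal or vertical segment. Put the middle point of the triple at an endpoint of a maximal such segment. Put one outer point on the segment and the other just beyond that endpoint.
- One coordinate stays bounded along an end of $\Gamma$. Send first an outer point and then the middle point to that end.

So $\psi'$ is an increasing homeomorphism of $\mathbb R$. If $\beta=0$, then $\psi$ is quadratic and $K_n$ is a Lorentz cone, with $\nu=2$. Assume $\beta>0$.

For $\lambda>0$ and $\theta\in\mathbb R$ define

$$\Lambda(\lambda,\theta)=\log\int_{\mathbb R}e^{\theta u-\lambda\psi(u)}\,du+\tfrac12\log\lambda .$$

**Lemma 7.** For each $(\lambda,\theta)$ there is $\sigma>0$ with the following property. For a direction $h=(\dot\lambda,\dot\theta)$, put $s=\dot\lambda/\lambda$ and $a=\sigma(\dot\theta-s\theta)$. Then

$$D^2\Lambda[h,h]=a^2+O(\beta)(a^2+s^2),\qquad D^3\Lambda[h,h,h]=-3a^2s+O(\beta)(|a|^3+|s|^3).$$

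*Proof.* Let $u_*$ minimize $\phi(u)=\lambda\psi(u)-\theta u$. Put $V(x)=\phi(u_*+\sigma x)-\phi(u_*)$, with $\sigma>0$ chosen so that $V'(1)=1$. Let $v=V'$. By the definition of $\beta$, on any interval $v$ differs from its chord by at most $\beta$ times its increment.

Put $r_j=2^{-j}v(2^j)$, so $r_0=1$. The chord property on $[0,2^{j+1}]$ gives $|r_j-r_{j+1}|\le2\beta r_{j+1}$. Hence $r_j\le2^j$ and $|r_j-1|\le4\beta2^j$.

The chord property on $[0,2^j]$ now gives $|v(x)-x|\le5\beta4^j$ on that interval. Therefore $|v(x)-x|\le20\beta(1+x^2)$ for all $x\ge0$.

On $[-x,x]$ the chord property gives $|v(x)+v(-x)|\le2\beta(v(x)+|v(-x)|)$. So $\frac13v(x)\le|v(-x)|\le3v(x)$ and $|v(x)+v(-x)|\le8\beta v(x)$. Integrating, we obtain for all real $x$

$$V(x)=\tfrac12x^2+O(\beta)(1+|x|^3),\qquad V(x)\ge\tfrac13(|x|-1).$$

In particular,

$$|e^{-V(x)}-e^{-x^2/2}|=O(\beta)(1+|x|^3)e^{-|x|/3}.$$

Under the probability density proportional to $e^{-V}$, all joint moments of $(x,V(x))$ of order at most three are therefore within $O(\beta)$ of those of $(\zeta,\zeta^2/2)$, where $\zeta$ is a standard Gaussian.

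The second and third derivatives of the logarithm of the integral are the corresponding cumulants of

$$\dot\theta u-\dot\lambda\psi(u)=ax-sV(x)+\text{const}.$$

For $a\zeta-s\zeta^2/2$ these cumulants are $a^2+s^2/2$ and $-3a^2s-s^3$. The term $\frac12\log\lambda$ contributes $-s^2/2$ and $s^3$. ∎

### 7.2 The barrier

Choose parameters $\varepsilon\in[\beta,1]$ and $m\ge1$ such that

$$\mu:=n\beta^3/\varepsilon^2\le\beta_0m.\tag{11}$$

Put $\tau=\beta^2/\varepsilon^2$ and define

$$G(\lambda,\theta)=\tau\sum_{i=1}^n\Lambda(\lambda,\theta_i)-m\log\lambda,\qquad F(t,z)=G^*(-\tau t,\tau z),$$

where $G=+\infty$ for $\lambda\le0$.

For a direction $h$, let $s$ and $a_i$ be as in Lemma 7. Put $\alpha_i=\sqrt\tau\,a_i$ and $r^2=|\alpha|^2+ms^2$. The map $h\mapsto(s,\alpha)$ is a linear isomorphism. Summing the estimates of Lemma 7 gives

$$\begin{aligned}D^2G[h,h]&=r^2+O(\beta|\alpha|^2+\mu s^2),\\ D^3G[h,h,h]&=-3|\alpha|^2s-2ms^3+O(\varepsilon|\alpha|^3+\mu|s|^3).\end{aligned}\tag{12}$$

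Fix $\beta_0$ so small that (11) and (12) imply

$$\tfrac12r^2\le D^2G[h,h]\le\tfrac32r^2,\qquad D^3G[h,h,h]=O(r^3).\tag{13}$$

Then $G+\frac m2\log\lambda$ is convex, so it has an affine minorant. Hence $G\to+\infty$ at every point of $\{\lambda=0\}$. Thus $G$ is closed and (S5) applies.

*The effective domain of $F$.* The support function of $\operatorname{dom}G^*$ is the recession function of $G$ [R, Theorem 13.3]. For $\lambda>0$, Laplace's principle shows that it equals

$$\lim_{R\to\infty}\frac{G(R\lambda,R\theta)}R=\tau\sum_i\sup_u\big(\theta_iu-\lambda\psi(u)\big)=\sup_{(t,z)\in E_n}\tau\big(\langle\theta,z\rangle-\lambda t\big).$$

For $\lambda<0$, the recession function and the last supremum are both infinite. They also agree at $\lambda=0$, because both are closed convex functions. By (S5), $F$ is finite exactly on $\operatorname{int}E_n$ and tends to $+\infty$ at its boundary.

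*The derivatives of $F$.* Let $(-\tau t,\tau z)=\nabla G(\omega)$ with $\omega=(\lambda,\theta)$. Let the direction $k$ correspond to $h$ under the differential of this relation. The Legendre identities are

$$DF[k]=D^2G[\omega,h],\qquad D^2F[k,k]=D^2G[h,h],\qquad D^3F[k,k,k]=-D^3G[h,h,h].\tag{14}$$

The direction $h=\omega$ has $(s,\alpha)=(1,0)$. So (13) and Cauchy–Schwarz give $DF[k]^2\le\frac32m\,D^2F[k,k]$.

*Homogenization.* Set $f=F/(2m)$ and

$$\Phi_\nu(y_0,y)=\nu\,\big(f(y/y_0)-\log y_0\big).$$

By (1), applied with $\frac32m$ in place of $\vartheta$,

$$f(y/y_0)-\log y_0\ge-\tfrac34\log(y_0+|y|)-\tfrac14\log y_0-\text{const}.$$

So $\Phi_\nu$ tends to $+\infty$ at all boundary points of $K_n$, including those with $y_0=0$. Moreover,

$$\mathcal S_f(k)\ge\tfrac14D^2f[k,k]\ge\frac{r^2}{16m}.\tag{15}$$

It remains to bound $\mathcal T_f$ and apply (H). The gradient inequality for $\Phi_\nu$ then follows from logarithmic homogeneity.

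**Case $\beta n^{1/3}>\beta_0$.** Take $\varepsilon=1$ and $m=1+n\beta^3/\beta_0$. By (13)–(15),

$$\mathcal T_f(k)=O(r^3/m)=O(\sqrt m)\,\mathcal S_f(k)^{3/2}.$$

By (H), $\Phi_\nu$ is a ν-LHSCB for some $\nu=O(m)=O(\beta^3n)$.

**Case $\beta n^{1/3}\le\beta_0$.** Take $\varepsilon=\beta n^{1/3}$ and $m=1$. Then $\mu=\varepsilon$, so (11) holds. By (12), its polarization, and (14),

$$DF[k]=s+O(\varepsilon r),\qquad D^2F[k,k]=|\alpha|^2+s^2+O(\varepsilon r^2),$$

$$D^3F[k,k,k]=3|\alpha|^2s+2s^3+O(\varepsilon r^3).$$

For $f=F/2$ the main terms cancel:

$$\mathcal T_f(k)=\tfrac12\big(3|\alpha|^2s+2s^3\big)-\tfrac32\big(|\alpha|^2+s^2\big)s+\tfrac12s^3+O(\varepsilon r^3)=O(\varepsilon r^3).$$

By (15) and (H), $\Phi_\nu$ is a ν-LHSCB for some $\nu=2+O(\beta n^{1/3})$.

This completes the proof of Theorem 2. ∎

## 8. Proof of Theorem 1

For $p\in\{1,\infty\}$, the cone statement follows from $\nu=n+1$. The ball statement follows from Theorem 3 with $D=1$ and the bound $\vartheta\le n$. Now let $1<p<\infty$ and $\psi(u)=|u|^p$.

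**The invariant.** We show that $\beta(\psi)\asymp\delta$. Convex conjugation swaps the coordinates of $\Gamma$, so it preserves $\beta$. Passing to the conjugate exponent also preserves $\delta$. We may therefore assume $p\le2$.

Put $\gamma=2-p\in[\delta,2\delta]$. Up to a constant factor, $\psi'(u)=\operatorname{sgn}(u)|u|^{1-\gamma}$. The points $u=0,\frac12,1$ give

$$\beta\ge2^{\gamma-1}-\tfrac12\ge\gamma/3 .$$

Next we show $\beta\le4\gamma$, for which we may assume $\gamma\le\frac12$. By oddness and homogeneity, it suffices to consider outer points $u_0\in[-1,1)$ and $u_2=1$. The two ratios in the definition of $\beta$ are then distribution functions on $[u_0,1]$, with densities proportional to $1$ and to $|u|^{-\gamma}$. They differ by at most the average over $[u_0,1]$ of the nonnegative function $|u|^{-\gamma}-1$. This average is at most $2\gamma/(1-\gamma)\le4\gamma$.

**Upper bounds.** We have

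$$K_n(\psi)=\{(y_0,t,z):y_0,t\ge0,\ ty_0^{p-1}\ge\|z\|_p^p\}.$$

Its section $t=y_0$ is $L_p^n$, and $B_p^n$ is a section of $L_p^n$. Apply Theorem 2 and (S3).

**Lower bounds.** We may assume $p\neq2$. We magnify a neighbourhood of the last coordinate vector. Let $z\in\mathbb R^{n-1}$ and $\varepsilon>0$.

The ball $B_p^n$ is affinely isomorphic to

$$Q_\varepsilon=\{(t,z):|1-\varepsilon t/p|^p+\varepsilon\|z\|_p^p\le1\}.$$

The cone $L_p^n$ is the closed cone over its section $x_0+x_n=2$. Put $\chi(s)=(1+s)^p-|1-s|^p$. This is an increasing homeomorphism of $[0,\infty)$ with $\chi'(0)=2p$. Writing $x_0=1+s$ and $x_n=1-s$ and rescaling, we see that the section is affinely isomorphic to the epigraph

$$Q_\varepsilon'=\Big\{(t,z):t\ge\frac{2p}{\varepsilon}\,\chi^{-1}\big(\varepsilon\|z\|_p^p\big)\Big\}.$$

For either family, let $\Psi_\varepsilon(z)$ be the least $t$ for which $(t,z)$ lies in the set. Then $\Psi_\varepsilon$ is convex and converges locally uniformly to $\sum_{i<n}\psi(z_i)$ as $\varepsilon\to0$.

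Apply to these sets the affine change of variables from Lemma 6, in dimension $n-1$. This preserves locally uniform convergence. When convex functions converge locally uniformly to a coercive function, their minima converge. So the Moreau envelopes of the $\Psi_\varepsilon$ converge pointwise to the envelope in Lemma 6.

The matched pair of Lemma 6 takes finitely many values. For small $\varepsilon$, both sets therefore satisfy

$$\Delta\gtrsim\delta(n-1)^{1/3}\rho^{2/3}.$$

Theorem 4, applied to $Q_\varepsilon$, gives $\vartheta(B_p^n)\gtrsim\delta^3n$, and always $\vartheta(B_p^n)\ge1$. Applying Theorem 4 and Proposition 5 to $Q'_\varepsilon$, as at the end of Section 6, gives

$$\nu(L_p^n)-2\gtrsim\delta n^{1/3}+\delta^3n .\qquad∎$$
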